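\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}

\begin{document}
\title{{\sl Towards chaos: Nonzero Lyapunov exponents on most of the phase space below the KAM regularity}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Above a certain order of differentiability, KAM theory fills most of the phase space of a nearly integrable Hamiltonian system with invariant tori. We show that below order $n+1$ this picture can be reversed. Every analytic, iso-energetically nondegenerate integrable Hamiltonian with $n\ge2$ degrees of freedom has $C^\infty$ perturbations, arbitrarily small in $C^\ell$ for any $\ell<n+1$, for which orbits with $2n-2$ nonzero Lyapunov exponents fill all but an arbitrarily small part of the phase space. The main tool is an abstract theorem: after one random, time-independent, $C^\infty$-small perturbation, the Lyapunov exponents of a symplectic map are close to its finite time exponents. It also shows that most such perturbations of the standard map with large parameter $K$ have metric entropy $\log(K/2)+o(1)$ and are hyperbolic on a set of area $1-o(1)$.
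\end{abstract}

\tableofcontents

\section{Introduction}
KAM theory, founded by Kolmogorov, Arnold and Moser, describes Hamiltonians $H=h(y)+P(x,y)$ with $n\ge2$ degrees of freedom that are close to a nondegenerate integrable one. If $P$ is small and regular enough, Lagrangian tori carrying quasi-periodic motions fill all but a small part of the phase space. The Lyapunov exponents vanish on these tori, so chaotic orbits are confined to a set of small measure.

How much regularity this requires has been studied since Moser \cite{Moser}. A torus with Diophantine index $\tau$ survives in class $C^\ell$ for $\ell>2\tau+2$, see Salamon \cite{Salamon}. Most tori survive for $\ell>2n$, see Bounemoura \cite{Bounemoura} and Koudjinan \cite{Koudjinan}, who improved on P\"oschel \cite{Poschel}. Albrecht \cite{Albrecht}, Tong and Li \cite{TL} and Paulusch \cite{Paulusch} replaced the H\"older condition by Dini conditions on a modulus of continuity.

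Converse results begin with Takens \cite{Takens}. Cheng and Wang \cite{CW} destroyed any single torus by a perturbation small in $C^{2n-\epsilon}$. Herman \cite{Herman} destroyed all invariant Lagrangian graphs of an integrable twist map, in a topology that corresponds to $C^{n+1-\epsilon}$ for flows; see also Wang \cite{Wang}. These theorems remove tori, but do not say what takes their place.

The expected answer, which goes back to Chirikov \cite{Chirikov}, is a chaotic region of large measure. Positive metric entropy near integrable systems has been obtained by Chen \cite{Chen}, Burago, Chen and Ivanov \cite{BCI}, and Berger and Turaev \cite{BT}, but in these constructions the hyperbolic set occupies a small region. The difficulty is already present in the standard map with a large parameter $K$, whose entropy is expected to be about $\log(K/2)$, see \cite{Chirikov,Sinai}. Duarte \cite{Duarte} showed that elliptic islands abound there, and Gorodetski \cite{Gorodetski} found transitive sets of full Hausdorff dimension. The $C^\infty$ perturbations of \cite{BT} have positive entropy, again created inside an island. Blumenthal, Xue and Young \cite{BXY} obtained an exponent of order $\log K$ after adding independent noise at every iterate, so that the system is no longer deterministic. Two questions thus remain:
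\begin{itemize}
\item \textit{When the perturbation is too rough for KAM theory, can hyperbolic orbits occupy most of the phase space?}
\item \textit{Can hyperbolicity observed over a finite time be made permanent, with the same exponents, by a smooth time-independent perturbation?}
\end{itemize}
Main Theorem \ref{main} answers the first question in Herman's range $\ell<n+1$, and Theorem \ref{abstract} answers the second.

The obstacle is cancellation. The derivative may be large on two consecutive time intervals and small on their union, because the direction expanded in the first is contracted in the second. Independent noise makes this unlikely. With a time-independent perturbation, however, an orbit that comes back meets the same perturbation again, and a smooth perturbation can act on one visit alone only very weakly if the other visits are close to it. We overcome this in three steps. Firstly, cancellation is unlikely at a point that is isolated from the rest of the orbit segment, even at a very small scale. Secondly, a very close return is unlikely unless there is a less close return in between. Iterating this, every point is either isolated or has very many neighbours. Thirdly, a stretch made of points of the latter kind has almost no entropy, and therefore almost no expansion, except on a set of tiny measure. In such a stretch there is nothing to cancel.

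Several ingredients come from elsewhere. Random perturbations acting at one point of an orbit are central in Kaloshin and Hunt \cite{KH}. Treating a fixed random medium as fresh noise up to the first return goes back to Kesten and Papanicolaou \cite{KP}; see also \cite{EGH}. The passage from time $t$ to time $2t$ with a summable loss follows the scheme of Goldstein and Schlag \cite{GS}. The third step uses Yomdin's reparametrization \cite{Yomdin} in the way Burguet \cite{Burguet} used it to compare entropy with exponents. The second step, and its combination with the third, are to our knowledge new.

Section \ref{results} states the abstract theorem and the Main Theorem, and Section \ref{applications} gives applications. Section \ref{proofmain} contains the construction of the Hamiltonian, followed by the proof of the abstract theorem. Section \ref{other} treats the standard map, and the Appendix collects three standard estimates.

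\section{Statement of results}\label{results}
\subsection{Preliminaries for tame maps and random perturbations}
We write $|\cdot|$ for the sup-norm and $B(z,\delta)$ for its closed balls. For a map $g$, let $[g]_k$ be the maximum of $1$ and of $\sup\|D^mg\|$, $1\le m\le k$. The letters $C,c$ denote positive constants that may change from line to line.

Let $X=(0,1)^{2d}$, with the standard symplectic form and Lebesgue measure $\mu$. For a symplectic matrix $A$, let $\alpha_1(A)\ge\dots\ge\alpha_d(A)\ge1$ be its $d$ largest singular values, and put $\psi_p=\log(\alpha_1\cdots\alpha_p)$ for $1\le p\le d$. Since $\psi_p(A)=\log\|\Lambda^pA\|$, we have
\begin{equation}\label{psi}
0\le\psi_p\le d\psi_1,\qquad \psi_p(AA')\le\psi_p(A)+\psi_p(A'),\qquad\psi_p(A^{-1})=\psi_p(A).
\end{equation}
We allow singularities, in the spirit of \cite{KS}, so that first return maps are covered.

\begin{definition}[Tame map]
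Let $F$ be an injective $C^\infty$ symplectic map from an open subset of $X$ of full measure into $X$. We call $F$ \emph{$(K,\kappa)$-tame} if for each $0<\delta<1$ there is a Borel set $X_\delta$ with $\mu(X\setminus X_\delta)\le K\delta^\kappa$ and the following property. For $z\in X_\delta$, the ball $B(z,\delta)$ lies in the domain of $F$, and $\|D^mF\|\le\delta^{-m^3}$ on it for all $m\ge1$.
\end{definition}
Such a map is an automorphism of $(X,\mu)$. The condition is empty when $K\delta^\kappa\ge1$.

Fix $\vartheta\in C_c^\infty((-1,1)^{2d})$, equal to $1$ on $[-3/4,3/4]^{2d}$, with $\|D^m\vartheta\|\le C^{m+1}(m!)^2$.

\begin{definition}[Random perturbation]\label{noise}
For integers $j\ge j_*:=\lceil(\log K)^2\rceil$ put
\[r_j=2^{-j},\qquad\sigma_j=2^{-j(\log j)^6}.\]
A \emph{cell of level $j$} is a cube $\nu=w+(-r_j,r_j)^{2d}$ with centre $w\in X\cap r_j\Z^{2d}$. To each cell attach a polynomial $Q_\nu$ of degree at most $2$ without constant term. All coefficients of all $Q_\nu$ are independent and uniform on $[-1,1]$. Let $\phi_\nu$ be the time-one map of the Hamiltonian
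\[\sigma_jr_j^2\,(\vartheta Q_\nu)\big((z-w)/r_j\big).\]
The parities of $w/r_j$ divide level $j$ into $2^{2d}$ classes of disjoint cells. We define $\Phi=\Phi_K$ as the composition of all $\phi_\nu$, class after class and level after level, coarser levels being applied first.
\end{definition}
Run level $j$ during a time interval of length $2^{-j}$, with a smooth time profile for each class. Then $\Phi$ is the time-one map of a $C^\infty$ Hamiltonian $R$ supported in $(0,1)\times\overline X$, and for every realization
\begin{equation}\label{small}
\|R\|_{C^m}\le C_m2^{-(\log K)^2}\qquad\text{for all }m.
\end{equation}
The $C^k$ norm of the vector field, integrated in time, is at most $(Ck)^{Ck}\sum_j\sigma_j2^{jk}$. The terms with $(\log j)^6\ge k+1$ have a bounded sum, so Lemma \ref{calculus} gives
\begin{equation}\label{Phik}
\log[\Phi]_k\le Ck^3\exp\big((k+1)^{1/6}\big).
\end{equation}
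The map $\Phi$ is drawn once, and \textit{the same map is used at every iterate}.

\subsection{Abstract theorem on finite time exponents}
Let $F$ be $(K,\kappa)$-tame and $G=\Phi_K\circ F$. Tameness gives
\begin{equation}\label{L2}
\|\psi_p(DG)\|_{L^2(\mu)}\le C\log K,
\end{equation}
so $G$ has Lyapunov exponents $\pm\chi_1,\dots,\pm\chi_d$ almost everywhere, with $\chi_1\ge\dots\ge\chi_d\ge0$. Let $\chi_p^{(t)}$ be the Birkhoff average, along the orbits of $G$, of the finite time exponent $t^{-1}\log\alpha_p(DG^t)$.

\begin{theorem}[Abstract theorem]\label{abstract}
Given $d\ge1$ and $0<\kappa<1$, there are $K_0$ and $C$ with the following property. If $K\ge K_0$, $F$ is $(K,\kappa)$-tame and $G=\Phi_K\circ F$, then for all integers $t\ge K^\kappa$ and $1\le p\le d$,
\[\E\int_X\big|\chi_p-\chi_p^{(t)}\big|\,{\rm d}\mu\le\frac C{\log t}.\]
\end{theorem}
No hyperbolicity or non-recurrence is assumed of $F$.

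\subsection{Hyperbolicity on most of the phase space}
Let $n\ge2$, $\T^n=\R^n/\Z^n$, and let $\mathcal D\subset\R^n$ be a bounded connected open set. We assume:
\begin{itemize}
\item[(H1)] Regularity: $h$ is real analytic on $\mathcal D$.
\item[(H2)] Iso-energetic nondegeneracy: $\det\begin{pmatrix}h_{yy}&h_y\\h_y^\top&0\end{pmatrix}$ is not identically zero.
\end{itemize}
An autonomous Hamiltonian flow always has two zero exponents, in the directions of the flow and of the energy. We call a point \textit{hyperbolic} if the other $2n-2$ are nonzero.

\begin{theorem}[Main Theorem]\label{main}
Assume (H1) and (H2). For every $\ell<n+1$ and $\varepsilon>0$ there is $P\in C_c^\infty(\T^n\times\mathcal D)$ with $\|P\|_{C^\ell}<\varepsilon$ such that the hyperbolic points of $h+P$ form a set of Lebesgue measure greater than $(1-\varepsilon)\,\mathrm{Leb}(\T^n\times\mathcal D)$.
\end{theorem}

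We add three comments.
\begin{itemize}
\item[(C1)] By Pesin's theory \cite{Pesin}, on almost every energy level the hyperbolic set is, up to a null set, a countable union of ergodic components of positive measure and positive entropy. We do not estimate their number.
\item[(C2)] For Kolmogorov nondegenerate $h$ and $\ell>2n$ the conclusion is false, by \cite{Bounemoura,Koudjinan}. The order $n+1$ is therefore correct up to a factor smaller than $2$. The range $n+1\le\ell\le2n$ is not treated here.
\item[(C3)] The perturbation consists of finitely many explicit bumps and a random term that is small in every $C^m$. The proof shows that most realizations of the random term work.
\end{itemize}

\section{Applications}\label{applications}
\subsection{Free motion on the torus}
For $h=\frac12(y_1^2+\dots+y_n^2)$ the determinant in (H2) is $-2h$, so the Main Theorem applies on any ball. With two degrees of freedom, perturbations small in $C^{3-\epsilon}$ make most orbits hyperbolic. For any fixed order $\ell$, the same holds in $C^\ell$ as soon as $n>\ell-1$. Thus no fixed number of derivatives protects systems with many degrees of freedom from global chaos.

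\subsection{The standard map}
Consider on $\T^2$ the map
\[f_K(x,y)=\Big(x+y+\frac K{2\pi}\sin2\pi x,\ y+\frac K{2\pi}\sin2\pi x\Big).\]
With $d=1$, the map $\Phi_K$ extends to a $C^\infty$ Hamiltonian diffeomorphism of $\T^2$. By \eqref{small}, $G_K=\Phi_K\circ f_K$ satisfies $\|G_K-f_K\|_{C^m}=\mathcal O(K^{-A})$ for all $m$ and $A$.

\begin{theorem}\label{standard}
For large $K$, the metric entropy and the top Lyapunov exponent of $G_K$ satisfy
\[\E\,\Big|\operatorname{ent}(G_K)-\log\frac K2\Big|\le\frac C{\log K},\qquad
\E\,\mu\Big\{\chi_1\le\log K-\sqrt{\log K}\Big\}\le\frac C{\sqrt{\log K}}.\]
\end{theorem}
\begin{remark}
Hence, with probability tending to $1$, the deterministic $C^\infty$ map $G_K$ has the entropy predicted for $f_K$ and is hyperbolic on a set of area $1-o(1)$. The theorem makes no assertion about $f_K$ itself.
\end{remark}

\section{Proof of Main Theorem \ref{main}}\label{proofmain}
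We first deduce the Main Theorem from Theorem \ref{abstract}, and then prove the latter.

\subsection{Construction of the hyperbolic Hamiltonian}
Put $d=n-1$, $x=(x',x_n)$ and $y=(y',y_n)$. We may assume $\ell\ge2$.

\medskip\noindent\textbf{Step 1: reduction to twist maps.}
By (H2), $h_{y_n}$ is not identically zero. By analyticity, both $h_{y_n}$ and the determinant in (H2) are nonzero at almost every point. Near such a point $(y',h)$ are coordinates, and the function $\omega_e(y')=h_{y'}/h_{y_n}$, evaluated on $\{h=e\}$, has an invertible derivative.

Cover all but an arbitrarily small part of $\mathcal D$ by finitely many boxes $\{y'\in B,\ h\in I\}$ with disjoint closures in $\mathcal D$. Here $B$ is an open cube and $I$ an open interval, so small that each $\omega_e$, $e\in\overline I$, is an analytic diffeomorphism near $\overline B$. It suffices to treat one box, with a perturbation supported in its closure. We may assume $h_{y_n}>0$ there. On the level $e$, the return map to $\{x_n=0\}$ is
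\[S_e(x',y')=(x'+\omega_e(y'),y')\qquad\text{on }\T^d\times B.\]

The function $\theta\cdot y'+u\,h(y)$ generates symplectic coordinates $(\theta,u,y',E)$, with
\[x'=\theta+u\,h_{y'},\qquad x_n=u\,h_{y_n},\qquad E=h(y).\]
We use them in the slab $-u_0\le u\le0$, where $u_0h_{y_n}<1$ on the closed box. Take a compact interval $I'\subset I$ and $\Theta\in C_c^\infty(I)$ equal to $1$ near $I'$. Given a smooth Hamiltonian $\mathcal R$ supported in $(0,1)\times\T^d\times\overline B$, set
\[P=\Theta(E)\,u_0^{-1}\,\mathcal R(1+u/u_0,\theta,y')\]
in the slab, and $P=0$ elsewhere. Then $\|P\|_{C^\ell}\le C\|\mathcal R\|_{C^\ell}$.

If $\mathcal R$ is small and $e\in I'$, then $\Theta=1$ near the part of $\{h+P=e\}$ in the slab, so $\dot u=1$ there. Hence the return map on this level is $\phi_{\mathcal R}\circ S_e$, where $\phi_{\mathcal R}$ is the time-one map of $\mathcal R$. Its return time is bounded above and below. Let $\mathfrak m$ be normalized Lebesgue measure on $\T^d\times B$, and let $\mathcal Z_e$ be the set where $\phi_{\mathcal R}\circ S_e$ has a zero exponent. Since $I'$ may fill almost all of $I$, it is enough to make
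\begin{equation}\label{goal}
\|\mathcal R\|_{C^\ell}\qquad\text{and}\qquad\int_{I'}\mathfrak m(\mathcal Z_e)\,{\rm d}e
\end{equation}
arbitrarily small. From now on we drop the primes on $x',y'$ and the index $e$. All constants are uniform in $e$.

\medskip\noindent\textbf{Step 2: returns to a small window.}
For small $\lambda>0$ let $W=(0,\lambda)^d\times B$. We identify $W$ with $X$ by rescaling $x$ and $y$. This multiplies the symplectic form by a constant, and makes $\mu$ the normalized measure on $W$. Let $\tau$ be the first return time to $W$ under $S$, and $S_W=S^\tau$ the first return map.

If $y$ is uniform in $B$ and $q\ge1$, the law of $q\omega(y)$ modulo $\Z^d$ has density $1+\mathcal O(1/q)$. Indeed, this density is a Riemann sum of mesh $1/q$ for the density of $\omega(y)$, which is Lipschitz on a Lipschitz domain. Therefore
\begin{equation}\label{pair}
\mathfrak m(W\cap S^{-q}W)=\lambda^{2d}\big(1+\mathcal O(1/q)\big).
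\end{equation}
From this and Kac's formula we obtain
\begin{equation}\label{returns}
\mu\{\tau\le T\}\le CT\lambda^d,\qquad\mu\{\tau>T\}\le\lambda^{-d}/T.
\end{equation}
The number of visits to $W$ at times $1,\dots,T$ has $\mathfrak m$-mean $T\lambda^d$. By \eqref{pair}, its variance is at most $T\lambda^d+CT\lambda^{2d}\log T$. Chebyshev's inequality gives, for $2\le T\le\lambda^{-d-1}$,
\begin{equation}\label{hit}
\mathfrak m\{z:S^qz\notin W\text{ for }1\le q\le T\}\le C/(T\lambda^d).
\end{equation}

\medskip\noindent\textbf{Step 3: the bump and tameness.}
Choose $a$ with $\max(\ell,d+1)<a<d+2$, which is possible since $\ell<n+1=d+2$. Put
\[\gamma=d+2-a,\qquad b=\lambda^{a-2},\qquad\eta=\lambda^{\gamma_1},\quad\text{where }0<\gamma_1<\min\Big(\frac\gamma2,\frac{a-\ell}\ell\Big).\]
Let $\vartheta_\eta\in C_c^\infty(X)$ equal $1$ at distance at least $\eta$ from $\partial X$, with $\|D^m\vartheta_\eta\|\le(C/\eta)^m(m!)^2$. Regard it as a function on $W$, and let $\Psi$ be the time-one map of
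\[U(x,y)=\tfrac b2\,(x_1^2+\dots+x_d^2)\,\vartheta_\eta(x,y).\]
We have $\|U\|_{C^\ell}\le C\lambda^a(\lambda\eta)^{-\ell}\to0$. In the coordinates of $X$, the vector field of $U$ has size at most $C\lambda^{a-1}/\eta<\eta$ and derivative at most $C\lambda^{a-1}/\eta^2<1$. In particular,
\begin{equation}\label{kick}
\Psi(x,y)=(x,y-bx)\qquad\text{at distance at least }2\eta\text{ from }\partial X.
\end{equation}

We claim that $F=\Psi\circ S_W$ is $(K,1/4)$-tame for $K=\lambda^{-C_1}$, if the constant $C_1>d$ is large enough. Let $\delta<K^{-4}$. Let $X_\delta$ consist of the points $z$ with $\tau(z)\le\delta^{-1/4}$ such that $S^qz$ is at distance at least $\delta^{1/2}$ from $\partial W$, in the original coordinates, for $0\le q\le\delta^{-1/4}$. By \eqref{returns} and invariance of $\mathfrak m$,
\[\mu(X\setminus X_\delta)\le C\lambda^{-d}\delta^{1/4}\le K\delta^{1/4}.\]
For $z\in X_\delta$, the images of $B(z,\delta)$ under these $S^q$ have diameter at most $C\delta^{3/4}$, so $\tau$ is constant on $B(z,\delta)$. In the coordinates of $X$ we have $[S^\tau]_m\le C^mm!\,\tau/\lambda$ on this ball. Lemma \ref{calculus} then gives
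\[\log[F]_m\le m^3\Big(C\log\frac1\lambda+\frac14\log\frac1\delta\Big),\]
with $C$ independent of $C_1$. For large $C_1$ this is at most $m^3\log(1/\delta)$, and the claim follows.

Transfer $\Phi=\Phi_K$ to $W$ and extend it by the identity. Let $\mathcal R$ generate first $\Psi$ and then $\Phi$, so that $\phi_{\mathcal R}=\Phi\circ\Psi$. It does not depend on $e$. By \eqref{small}, $\|\mathcal R\|_{C^\ell}\to0$ as $\lambda\to0$, and $\|D\Phi-\mathrm{Id}\|$ is smaller than any power of $\lambda$. The first return map of $\phi_{\mathcal R}\circ S$ to $W$ is $G=\Phi\circ F$.

\medskip\noindent\textbf{Step 4: hyperbolicity for a finite time.}
Call $z\in W$ \textit{good} if $\tau(z)\ge\lambda^{-d+\gamma/2}$ and $S_Wz$ is at distance at least $2\eta$ from $\partial X$. By \eqref{returns}, the other points have measure at most $C\eta$. At a good point $\tau b\ge\lambda^{-\gamma/2}$. By \eqref{kick}, $DF$ maps a tangent vector $(\xi,\zeta)$, written in the original coordinates, to
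\[\xi'=\xi+\tau D\omega\,\zeta,\qquad\zeta'=\zeta-b\xi'.\]
If $|\xi|\le2|\zeta|/b$, then $|\xi'|\ge c\tau|\zeta|$, and hence
\[|\zeta'|\ge\tfrac34b|\xi'|\ge c\lambda^{-\gamma/2}|\zeta|.\]
Thus at good points $DG$ also preserves the cone $\{|\xi|\le2|\zeta|/b\}$, and multiplies $|\zeta|$ by at least $c\lambda^{-\gamma/2}$ in it. This cone contains the $d$-plane $\{\xi=0\}$.

Let $t=\lceil\eta^{-1/2}\rceil$. Since $G$ preserves $\mu$, the points $z,\dots,G^{t-1}z$ are all good outside a set of measure $C\eta^{1/2}$. For such $z$ and small $\lambda$, the min-max principle gives
\[t^{-1}\log\alpha_d(DG^t(z))\ge\frac\gamma4\log\frac1\lambda\ge2.\]
The left side is nonnegative everywhere. Its Birkhoff average therefore satisfies $\chi_d^{(t)}\ge1$ outside a set of measure $C\eta^{1/2}$.

\medskip\noindent\textbf{Step 5: hyperbolicity for all time.}
Put $\kappa=\min(1/4,\gamma_1/2C_1)$. Then $F$ is $(K,\kappa)$-tame and $t\ge K^\kappa$, so Theorem \ref{abstract} gives
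\[\E\,\mu\{\chi_d=0\}\le C\eta^{1/2}+\frac C{\log t}\le\frac C{\log(1/\lambda)}.\]
On almost every orbit that meets $W$, the exponents of $\phi_{\mathcal R}\circ S$ are those of $G$ divided by the mean return time, which is finite by Kac's formula. Up to a null set, a point of $\mathcal Z_e$ therefore either misses $W$ at times $1,\dots,T$, or enters $\{\chi_d=0\}$ at one of these times. Before its first entrance it moves by $S$. With $T=\lceil\lambda^{-d}\sqrt{\log(1/\lambda)}\rceil$, estimate \eqref{hit} yields
\[\E\,\mathfrak m(\mathcal Z_e)\le\frac C{T\lambda^d}+T\lambda^d\,\E\,\mu\{\chi_d=0\}\le\frac C{\sqrt{\log(1/\lambda)}}.\]
Integrate over $e\in I'$. Both quantities in \eqref{goal} tend to $0$ in probability as $\lambda\to0$, which proves the Main Theorem. \qed

\subsection{From finite time to infinite time: proof of Theorem \ref{abstract}}
In this subsection constants depend only on $d$ and $\kappa$, and $K$ is large. Let $Z_0$ be uniform in $X$ and independent of $\Phi$. The symbols $\PP$ and $\E$ now refer to both. Put
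\[Z_s=G^sZ_0,\qquad A_{s,u}=DG^{u-s}(Z_s).\]
For every $s$, the pair $(\Phi,Z_s)$ has the same law as $(\Phi,Z_0)$. Fix $p$ and write $\psi=\psi_p$. The cancellation at time $s$ within $[s_0,s_1]$ is
\[\Delta(s_0,s,s_1)=\psi(A_{s_0,s})+\psi(A_{s,s_1})-\psi(A_{s_0,s_1})\ge0.\]

\begin{lemma}[A cell visited once]\label{once}
Let $j\ge j_*$ and $0\le s_0<s\le s_1$. Let $\mathcal J$ be the event that $\operatorname{dist}(Z_s,\partial X)\ge r_j$ and $|Z_u-Z_s|>3r_j$ for all $u\ne s$ with $s_0<u\le s_1$. There are constants $C_0,c_0>0$ such that, for $0<\rho<1$ and $v>0$,
\begin{align}
\PP\big(\mathcal J,\ |Z_s-Z_{s_0}|\le\rho\big)&\le\sigma_j^{-C_0}\rho,\label{once1}\\
\PP\big(\mathcal J,\ \Delta(s_0,s,s_1)\ge v\big)&\le\sigma_j^{-C_0}e^{-c_0v}.\label{once2}
\end{align}
\end{lemma}
\begin{proof}
We may take $s_0=0$. On $\mathcal J$ there is a cell $\nu$ of level $j$ whose centre $w$ satisfies $|Z_s-w|\le r_j/2$. There are at most $r_j^{-2d}\le\sigma_j^{-2d}$ cells, so we may fix $\nu$ and add this condition to $\mathcal J$.

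Write $\Phi=\Phi^+\circ\phi_\nu\circ\Phi^-$, where $\Phi^\pm$ do not depend on $Q_\nu$, and $\Phi^+$ involves only levels $j'\ge j$. Then $\Phi^+\circ\phi_\nu$ moves points by at most $C\sigma_jr_j\le r_j/10$, and the derivatives of $\Phi^+$ and its inverse have norm at most $2$. Let $G_\nu=\Phi^+\circ\Phi^-\circ F$.

On $\mathcal J$, at each step $Z_{u-1}\mapsto Z_u$ with $u\ne s$ and $u\le s_1$, the map $\phi_\nu$ is evaluated at distance more than $2r_j$ from $w$, where it is the identity. At these steps $G$ and its derivative agree with those of $G_\nu$. At step $s$ it is evaluated at
\[z=\Phi^-FG_\nu^{s-1}Z_0,\qquad|z-w|\le3r_j/5.\]
Condition on $Z_0$ and on all polynomials other than $Q_\nu$. This determines $z$, and we may assume $|z-w|\le3r_j/5$.

Near $z$ the cut-off $\vartheta$ equals $1$ along the flow defining $\phi_\nu$. In the variable $\zeta=(z-w)/r_j$ this flow is $\dot\zeta=\sigma_j(Y\zeta+\xi)$, where $Y\in\mathfrak{sp}(2d)$ and $\xi\in\R^{2d}$ are independent, bounded, and have bounded densities. Hence $g=D\phi_\nu(z)=e^{\sigma_jY}$ lies in a fixed compact set $\mathcal U\subset\mathrm{Sp}(2d)$, and has density at most $\sigma_j^{-C}$ with respect to Haar measure. Given $g$, the point $\phi_\nu(z)$ has density at most $C(\sigma_jr_j)^{-2d}$. Since $\Phi^+$ preserves $\mu$, the pair
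\[(z',g),\qquad z'=\Phi^+\phi_\nu(z),\]
has density at most $\sigma_j^{-C}$ on $X\times\mathcal U$.

On $\mathcal J$ we have $Z_s=z'$, which proves \eqref{once1}. Moreover, on $\mathcal J$,
\[A_{0,s}=M_2\,g\,M_1,\qquad A_{s,s_1}=M_3,\]
where $M_1=D(\Phi^-FG_\nu^{s-1})(Z_0)$ is fixed by the conditioning, and $M_2=D\Phi^+((\Phi^+)^{-1}z')$ and $M_3=DG_\nu^{s_1-s}(z')$ are functions of $z'$. By \eqref{psi},
\[\Delta(0,s,s_1)\le\psi(M_3M_2)+\psi(M_1)-\psi(M_3M_2\,g\,M_1)+C.\]
For each fixed $z'$, Lemma \ref{matrix} bounds the Haar measure of the set of $g\in\mathcal U$ for which the right side is at least $v$ by $Ce^{-c_0v}$. Integrating over $z'$ proves \eqref{once2}.
\end{proof}

Now fix $t\ge K^\kappa$, put $L=\log t$, and define
\begin{gather*}
\delta=t^{-(3+1/\kappa)/\kappa},\qquad k=\lceil L^3\rceil,\qquad q=\lceil L^{3/4}\rceil,\\
j_0=\lceil\exp(L^{2/3})\rceil,\qquad j_{i+1}=\lceil L^7\rceil j_i,\qquad\rho_i=6r_{j_i}\quad(0\le i\le q).
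\end{gather*}
For large $K$ we have
\begin{equation}\label{parameters}
\mu(X\setminus X_\delta)\le t^{-3},\qquad j_*\le j_0\le j_q\le\sqrt t,\qquad r_{j_0}\le\delta.
\end{equation}
Partition $X$ by a grid of cubes of side $\rho_0$, and put $M=\lfloor6^{2d}(2t+1)2^{-q}\rfloor$. A time $s\in[0,2t]$ is called \textit{isolated} if $|Z_u-Z_s|>\rho_q$ for all other $u\in[0,2t]$.

\begin{lemma}[Isolated or crowded]\label{crowded}
With probability at least $1-Ct^{-2}$, all of $Z_0,\dots,Z_{2t}$ belong to $X_\delta$, and the points $Z_s$ at non-isolated times lie in at most $M$ grid cubes.
\end{lemma}
\begin{proof}
The first assertion follows from \eqref{parameters}. By \eqref{once1} with $s_1=s$, and since
\[\sigma_{j_i}^{-C_0}\rho_{i+1}\le6\cdot2^{j_i(C_0L^6-L^7)}\le t^{-6},\]
we may also assume the following for all $0\le u<s\le2t$ and $i<q$:
\begin{equation}\label{between}
|Z_u-Z_s|\le\rho_{i+1}\quad\Longrightarrow\quad|Z_{u'}-Z_s|\le\rho_i/2\ \text{ for some }u<u'<s.
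\end{equation}

We claim that if $u<s$ and $|Z_u-Z_s|\le\rho_i$, then $[u,s]$ contains at least $2^i+1$ times whose points are within $\rho_0+\dots+\rho_i$ of both $Z_u$ and $Z_s$. For $i=0$ take the two endpoints. To pass from $i$ to $i+1$, take $u'$ as in \eqref{between}. Then $Z_{u'}$ is within $\rho_i$ of both $Z_u$ and $Z_s$, and we apply the claim to $[u,u']$ and to $[u',s]$.

Taking $i=q$, each non-isolated point has at least $2^q$ of the points $Z_0,\dots,Z_{2t}$ within distance $2\rho_0$. Each of these $2t+1$ points is within $2\rho_0$ of at most $6^{2d}$ grid cubes. Hence at most $M$ cubes contain a non-isolated point.
\end{proof}

\begin{lemma}[Few cubes, little expansion]\label{entropy}
There is a constant $C_2$ such that the following holds for every realization of $\Phi$ and every $1\le u\le t$. Let $Y_u$ be the set of $z$ such that $z,Gz,\dots,G^{u-1}z$ belong to $X_\delta$, lie in at most $M$ grid cubes, and
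\[\|DG^u(z)\|\ge\exp(C_2t/L^2).\]
Then $\mu(Y_u)\le t^{-4}$.
\end{lemma}
\begin{proof}
Let $N=\lceil u/k\rceil$. The \textit{code} of $z\in Y_u$ is the sequence of grid cubes containing $G^{ik}z$, $0\le i<N$. To list the codes, first choose $M$ cubes and then choose each entry among them. Since $M\le t$, and $2^q$ is much larger than $j_0L^2$, the number of codes is at most
\begin{equation}\label{codes}
\exp(CMj_0)\,t^N\le\exp(Ct/L^2).
\end{equation}

Fix a code and a point $z^*\in Y_u$ with this code. Put $z_i=G^{ik}z^*$ and $\Lambda=(2/\delta)^k$, so that $\log\Lambda\le CL^4$. On the $\delta$-balls around $z^*,\dots,G^{u-1}z^*$ we have $\|DG\|\le2/\delta$. On the same balls, tameness, \eqref{Phik} and Lemma \ref{calculus} give $\log[G]_k\le\exp(3\sqrt L)$.

Let $g_i$ be the restriction to $B(z_i,3\rho_0)$ of $G^k$, or of $G^{u-(N-1)k}$ if $i=N-1$. Since $3\rho_0\Lambda\le\delta$, the intermediate images stay in the $\delta$-balls above. Thus $g_i$ is smooth, $\|Dg_i\|\le\Lambda$, and by Lemma \ref{calculus}
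\[\log[g_i]_k\le k^2\big(\log k+\exp(3\sqrt L)\big)\le\log(1/\rho_0).\]
In particular $\|D^mg_i\|\le\Lambda\rho_0^{1-m}$ for $1\le m\le k$.

Every point with the given code satisfies $|G^{ik}z-z_i|\le\rho_0$ for $i<N$. By Lemma \ref{yomdin}, the integral of $\|DG^u\|$ over these points is at most
\[C\Lambda\big(Ck^4\Lambda^{1/k}\big)^N\le\exp(Ct/L^2),\]
because $N\le t/L^3+1$ and $\log\Lambda^{1/k}\le CL$. Sum over the codes using \eqref{codes}. For large $C_2$, Markov's inequality gives $\mu(Y_u)\le\exp(-t/L^2)\le t^{-4}$.
\end{proof}

We now estimate $\Delta(0,t,2t)$. Apply \eqref{once2} with $j=j_q$ and $v=t^{2/3}$. By \eqref{parameters}, its right side is at most $t^{-4}$. Together with Lemmas \ref{crowded} and \ref{entropy}, this shows that outside an event of probability $Ct^{-2}$:
\begin{itemize}
\item[(i)] the conclusion of Lemma \ref{crowded} holds;
\item[(ii)] $\Delta(0,s,2t)\le t^{2/3}$ for every isolated time $s\in[t,2t)$;
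\item[(iii)] $Z_t\notin Y_u$ for $1\le u\le t$.
\end{itemize}
Assume (i)--(iii). Let $s$ be the first isolated time in $[t,2t)$, or $s=2t$ if there is none. No time in $[t,s)$ is isolated, so (i) and (iii) give $\psi(A_{t,s})\le Ct/L^2$. By \eqref{psi},
\[\psi(A_{0,t})\le\psi(A_{0,s})+\psi(A_{t,s}),\qquad\psi(A_{t,2t})\le\psi(A_{t,s})+\psi(A_{s,2t}).\]
Using (ii), or $\Delta(0,2t,2t)=0$ when $s=2t$, we get
\[\Delta(0,t,2t)\le2\psi(A_{t,s})+\Delta(0,s,2t)\le Ct/L^2.\]
By \eqref{L2} and the Cauchy--Schwarz inequality, the exceptional event contributes at most $Ct\log K\cdot t^{-1}\le CL$ to $\E\,\Delta(0,t,2t)$. By stationarity,
\[\frac1t\E\,\psi(A_{0,t})-\frac1{2t}\E\,\psi(A_{0,2t})=\frac1{2t}\E\,\Delta(0,t,2t)\le\frac C{(\log t)^2}.\]
This holds for every $t\ge K^\kappa$. Sum it over $t,2t,4t,\dots$. By the theorems of Kingman and Oseledets, $u^{-1}\E\,\psi(A_{0,u})$ converges to $\E\int(\chi_1+\dots+\chi_p)\,{\rm d}\mu$ as $u\to\infty$. Hence
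\[\E\int_X\sum_{i\le p}\big(\chi_i^{(t)}-\chi_i\big)\,{\rm d}\mu\le\frac C{\log t}.\]
The integrand is nonnegative almost everywhere, by subadditivity. Taking the difference of the sums for $p$ and $p-1$ proves Theorem \ref{abstract}. \qed

\section{Proof of other results}\label{other}
\subsection{Proof of Theorem \ref{standard}}
Cut $\T^2$ along $\{x=0\}$ and $\{y=0\}$ to obtain $X$. For $\delta<K^{-4}$, let $X_\delta$ consist of the points $z$ such that $z$ and $f_K(z)$ are at distance more than $2K\delta$ from the cuts. This shows that $f_K$ is $(K,1/4)$-tame for large $K$.

Write tangent vectors in the coordinates $\xi={\rm d}x$, $\zeta={\rm d}x-{\rm d}y$. Then $Df_K$ acts by
\[\xi'=(2+K\cos2\pi x)\,\xi-\zeta,\qquad\zeta'=\xi.\]
Since $\|D\Phi-\mathrm{Id}\|\le K^{-1}$, in these coordinates $\|DG_K\|\le(K|\cos2\pi x|+3)(1+C/K)$. As $\int_0^1\log|\cos2\pi x|\,{\rm d}x=-\log2$, every realization satisfies
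\begin{equation}\label{upper}
\chi_1\le\log K+1,\qquad\int\chi_1\,{\rm d}\mu\le\log(K/2)+CK^{-1/2}.
\end{equation}

Where $|\cos2\pi x|\ge K^{-1/2}$, the derivative $DG_K$ preserves the cone $\{|\zeta|\le|\xi|\}$, and multiplies $|\xi|$ by $K|\cos2\pi x|(1+\mathcal O(K^{-1/2}))$ in it. Let $t=\lceil K^{1/4}\rceil$. The first $t$ points of an orbit all lie in this region, except for initial points in a set of measure $CK^{-1/4}$. On the exceptional set we use $\log\alpha_1\ge0$ and $\log|K\cos2\pi x|\le\log K$. By invariance of $\mu$,
\[\int\chi_1^{(t)}\,{\rm d}\mu=\frac1t\int\log\alpha_1(DG_K^t)\,{\rm d}\mu\ge\log(K/2)-CK^{-1/4}\log K.\]
Theorem \ref{abstract} now gives
\[\E\int\chi_1\,{\rm d}\mu\ge\log(K/2)-C/\log K.\]
For a $C^2$ area-preserving surface diffeomorphism, Pesin's formula \cite{Pesin} states that the metric entropy equals $\int\chi_1\,{\rm d}\mu$. With \eqref{upper}, this proves the first estimate. The function $\log K+1-\chi_1$ is nonnegative and its mean is bounded by a constant, so Markov's inequality proves the second. \qed

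\section{Appendix}
\subsection{Compositions and flows}
\begin{lemma}\label{calculus}
(a) We have $[g\circ f]_k\le k^k[g]_k[f]_k^k$. A composition of $b$ maps, each with $[\,\cdot\,]_k\le M$, satisfies $[\,\cdot\,]_k\le(kM)^{kb}$.

(b) Let $V_u$, $0\le u\le1$, be a compactly supported vector field with $\int\|DV_u\|\,{\rm d}u\le1$ and $\int\max_{1\le m\le k}\|D^mV_u\|\,{\rm d}u\le M$, where $M\ge1$. Its time-one map satisfies $[\phi]_k\le(3k^kM)^{2k}$.
\end{lemma}
\begin{proof}
The formula of Fa\`a di Bruno for a derivative of order $m\le k$ has at most $k^k$ terms. This gives the first bound in (a). The second follows by adding one map at a time on the right.

For (b), let $a_m$ be the supremum of the $m$-th derivative of the flow. The variational equations give $a_1\le3$ and $a_m\le3k^kM\max a_{m_1}\cdots a_{m_i}$, the maximum being over $i\ge2$ and $m_1+\dots+m_i=m$. By induction, $a_m\le(3k^kM)^{2m-1}$.
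\end{proof}

\subsection{Products with a random symplectic matrix}
\begin{lemma}\label{matrix}
Let $\mathcal U\subset\mathrm{Sp}(2d)$ be compact. There are $C,c_0>0$ such that, for all symplectic $A,A'$, all $p\le d$ and all $v\in\R$,
\[\mathrm{Haar}\{g\in\mathcal U:\psi_p(A'gA)\le\psi_p(A')+\psi_p(A)-v\}\le Ce^{-c_0v}.\]
\end{lemma}
\begin{proof}
Write $A=O_1\Sigma O_2$ and $A'=O_1'\Sigma'O_2'$. Here the outer factors are orthogonal and symplectic, and $\Sigma,\Sigma'$ are diagonal and begin with the $d$ largest singular values in decreasing order. Let $\mathfrak d_p$ denote the leading principal minor of order $p$. Then
\[\psi_p(A'gA)\ge\log|\mathfrak d_p(\Sigma'O_2'gO_1\Sigma)|=\psi_p(A')+\psi_p(A)+\log|\mathfrak d_p(O_2'gO_1)|.\]
Haar measure is bi-invariant, and $O_2'gO_1$ stays in a fixed compact set. The function $\mathfrak d_p$ is analytic and not identically zero on the connected group $\mathrm{Sp}(2d)$. By the Weierstrass preparation theorem, the part of a compact set where $|\mathfrak d_p|\le e^{-v}$ has measure at most $Ce^{-c_0v}$.
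\end{proof}

\subsection{Yomdin's estimate for curves}
The following is the one-dimensional case of the argument in \cite{Yomdin}. We give the proof because the dependence on $k$ matters.

\begin{lemma}\label{yomdin}
Let $k\ge2$, $\Lambda\ge1$ and $0<\rho\le1$. For $0\le i<N$, let $g_i:B(z_i,3\rho)\to\R^{2d}$ satisfy $\|D^mg_i\|\le\Lambda\rho^{1-m}$ for $1\le m\le k$. Let $\mathcal B$ be the set of $z$ such that $g_{i-1}\circ\dots\circ g_0(z)\in B(z_i,\rho)$ for $0\le i<N$. Then, with $C=C(d)$,
\[\int_{\mathcal B}\|D(g_{N-1}\circ\dots\circ g_0)\|\le C\Lambda\big(Ck^4\Lambda^{1/k}\big)^N.\]
\end{lemma}
\begin{proof}
Call a curve $\gamma:[0,1]\to B(z_i,3\rho)$ \textit{$i$-small} if $|\gamma^{(m)}|\le\rho$ for $1\le m\le k$. For such a curve, $|(g_i\circ\gamma)^{(k)}|\le k^k\Lambda\rho$. Cut $[0,1]$ into $\lceil k\Lambda^{1/k}\rceil$ equal parts; here and below each part is reparametrized affinely by $[0,1]$. By Taylor's formula, on each part $g_i\circ\gamma=\pi+\pi_1$, where $\pi$ is a polynomial of degree less than $k$ and $|\pi_1^{(m)}|\le\rho$ for $0\le m\le k$.

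The parameters mapped into $B(z_{i+1},\rho)$ belong to $\{|\pi-z_{i+1}|\le2\rho\}$, which is a union of at most $4dk$ intervals. On each of them, Markov's inequality for polynomials gives $|\pi^{(m)}|\le2\rho(2k^2)^m$ for $m\ge1$. After a further division into $6k^2$ equal parts, $g_i\circ\gamma$ is $(i+1)$-small on each part. Thus one $i$-small curve produces at most $Ck^4\Lambda^{1/k}$ curves that are $(i+1)$-small and cover the relevant parameters.

A segment in $B(z_0,\rho)$ parallel to a coordinate axis consists of two $0$-small curves. A small curve has length at most $\rho$, and the last map multiplies lengths by at most $\Lambda$. Along the part of the segment in $\mathcal B$, the integral of the norm of the corresponding partial derivative of $g_{N-1}\circ\dots\circ g_0$ is therefore at most $2\rho\Lambda(Ck^4\Lambda^{1/k})^{N-1}$. Integrate over parallel segments and sum over the axes.
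\end{proof}

\end{document}
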